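\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathabx,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{thmi}{Theorem}
\newtheorem{cori}[thmi]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{exmp}{Example}

\newcommand{\MCG}{\mathcal{MCG}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\nest}{\sqsubseteq}
\newcommand{\propnest}{\sqsubsetneq}
\newcommand{\stab}{\operatorname{Stab}}
\newcommand{\ff}{\mathbf f}
\newcommand{\bS}{\boldsymbol{\mathfrak S}}

\title[Coarse embeddings of products of trees detect subgroups]{Coarse embeddings of products of trees detect products of free subgroups}
\author{Claude}
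\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A finitely generated subgroup of a mapping class group contains a coarsely embedded product of $k$ non-abelian free groups if and only if it contains such a product as a subgroup. This extends a theorem of Hagen and Sisto from mapping class groups to their subgroups, proves their conjecture on handlebody groups, and gives the exact number of factors for braid groups of closed hyperbolic surfaces. A refinement shows that a coarse embedding between mapping class groups cannot decrease complexity. We also extend the Hagen--Sisto obstruction to all hierarchically hyperbolic spaces of bounded geometry. Throughout, the free factors can be replaced by graphs of exponential growth, and coarse embeddings by regular maps.
\end{abstract}

\maketitle

\section{Introduction}

The largest $k$ for which $F_2^k$ coarsely embeds in a finitely generated group is a quasi-isometry invariant that cannot increase on passing to subgroups. Hagen and Sisto \cite{HS} computed it for mapping class groups, Torelli groups and Johnson kernels. In each case it equals the largest $k$ for which $F_2^k$ is a subgroup. The two numbers differ in general: an irreducible cocompact lattice in $\mathrm{PGL}_2(\mathbb Q_p)\times\mathrm{PGL}_2(\mathbb Q_q)$ is quasi-isometric to $F_2^2$ and has no such subgroup. We show that they agree for every finitely generated subgroup of a mapping class group, however distorted.

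Let $\Sigma=\Sigma_{g,p}$ be the oriented surface of genus $g$ with $p$ punctures. We always assume that its complexity $\xi(\Sigma)=3g+p-3$ is positive. A map between graphs of bounded degree is \emph{regular} \cite{BST} if it is lipschitz and its fibres have uniformly bounded cardinality. Every coarse embedding is regular.

\begin{thmi}\label{thm:subgroups}
Let $H$ be a finitely generated group with a finite-index subgroup that embeds in some $\MCG(\Sigma)$. For $k\geq1$, the following are equivalent.
\begin{enumerate}
\item Some product of $k$ bounded-degree graphs of exponential growth admits a regular map to $H$.
\item There is a coarse embedding $F_2^k\to H$.
\item There is a quasi-isometric embedding $F_2^k\to H$.
\item $F_2^k$ is isomorphic to an undistorted subgroup of $H$.
\item $F_2^k$ is isomorphic to a subgroup of $H$.
\end{enumerate}
\end{thmi}

For $H=\MCG(\Sigma)$ and $g\geq 2$, the equivalence of (2)--(5) is \cite[Theorem 1]{HS}. Right-angled Artin groups embed in mapping class groups \cite{Kob}, so Theorem \ref{thm:subgroups} also covers their finitely generated subgroups. By \cite{HW} it covers all finitely generated Coxeter groups, for which it reduces \cite[Problem 3]{HS} to algebra.

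Condition (5) is often easy to decide. Our first application proves \cite[Conjecture 1]{HS}, which was stated for quasi-isometric embeddings.

\begin{cori}\label{cor:handlebody}
For the handlebody group of genus $g\geq2$, the conditions of Theorem \ref{thm:subgroups} hold exactly when $k\leq g-1$.
\end{cori}

The second gives the optimal bound requested in \cite[Problem 2]{HS}.

\begin{cori}\label{cor:braids}
For the surface braid group $B_n(\Sigma_g)$, with $g\geq2$ and $n\geq1$, the conditions of Theorem \ref{thm:subgroups} hold exactly when
\[k\leq\min\{n,\ g-1+\lfloor n/2\rfloor\}.\]
In particular, for fixed $n$ the groups $B_n(\Sigma_g)$ with $2\leq g\leq\lceil n/2\rceil+1$ are pairwise not quasi-isometric.
\end{cori}

Theorem \ref{thm:subgroups} comes from a stronger statement, which allows one further factor of arbitrary growth.

\begin{thmi}\label{thm:extra}
Let $H\leq\MCG(\Sigma)$ be any subgroup. Let $Y_1,\dots,Y_k$, where $k\geq1$, be bounded-degree graphs of exponential growth, and let $Z$ be a finitely generated group. Suppose that there is a regular map $Y_1\times\dots\times Y_k\times Z\to\MCG(\Sigma)$ with image in $H$. Then at least one of the following holds.
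\begin{enumerate}
\item $H$ contains $F_2^{k+1}$.
\item For some $l\geq0$, the group $H$ contains $F_2^k\times\Z^l$ and $Z$ has growth $O(r^l)$.
\end{enumerate}
\end{thmi}

Thus $F_2^k\times\Z$ coarsely embeds in $H$ only if it is a subgroup. When $k$ is maximal, the same is true of $F_2^k\times\Z^l$ for every $l$. This has the following consequence.

\begin{cori}\label{cor:complexity}
If there is a regular map $\MCG(\Sigma')\to\MCG(\Sigma)$, for instance a coarse embedding, then $\xi(\Sigma')\leq\xi(\Sigma)$.
\end{cori}

For coarse embeddings, \cite{HS} gives $\lceil\xi(\Sigma')/2\rceil\leq\lceil\xi(\Sigma)/2\rceil$.

\begin{exmp}
For even $g\geq4$, there is no coarse embedding of $\MCG(\Sigma_{0,3g+1})$ in $\MCG(\Sigma_g)$. These groups contain the same powers of $F_2$, and their virtual cohomological dimensions, $3g-2$ and $4g-5$, give no obstruction.
\end{exmp}

\begin{exmp}
The first alternative in Theorem \ref{thm:extra} cannot be omitted. For $l\geq2$, some cocompact lattice $\Lambda$ of $\mathbb H^{l+1}$ embeds in a right-angled Artin group \cite{BHW}. Horospheres give a coarse embedding of $F_2^k\times\Z^l$ in $F_2^k\times\Lambda$, although the latter group does not contain $\Z^{k+2}$.
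\end{exmp}

The method also applies to hierarchically hyperbolic spaces (HHSs). The main theorem of \cite{HS} concerns coarse embeddings of products of trees in \emph{standard} HHSs. Theorem \ref{thm:main} treats regular maps, arbitrary factors of exponential growth, and every HHS of bounded geometry. To state its simplest consequence, call three points a \emph{$\tau$--tripod} if their three Gromov products are all at least $\tau$.

\begin{cori}\label{cor:HHS}
Let $(X,\mathfrak S)$ be an HHS of bounded geometry. If a product of $k$ bounded-degree graphs of exponential growth admits a regular map to $X$, then for every $\tau$ there are pairwise orthogonal $U_1,\dots,U_k\in\mathfrak S$ such that each $\mathcal CU_i$ contains a $\tau$--tripod.
\end{cori}

In a standard HHS, each $\mathcal CU$ that is not bushy is uniformly bounded, a uniform quasiline or a uniform quasiray, so this contains \cite[Corollary 7]{HS}. For hierarchically hyperbolic groups (HHGs) we obtain the next statement. For coarse embeddings of $F_2^k$ it follows from \cite[Corollary 3.4]{HS} when domain stabilisers act coboundedly. We need no such hypothesis.

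\begin{cori}\label{cor:HHG}
Let $G$ be an HHG. If a product of $k$ bounded-degree graphs of exponential growth admits a regular map to $G$, then $F_2^k$ quasi-isometrically embeds in $G$.
\end{cori}

Products of spaces of exponential growth were studied earlier by Bensaid \cite{Ben}, following a strategy of Gromov based on filling functions. He proved that the number of factors in a coarsely embedded product is at most the quasiflat rank of the target, when this is a mapping class group or a proper cocompact CAT(0) space. He also proved that the rank of symmetric spaces and buildings without Euclidean factor is monotone under coarse embeddings. Hume, Mackay and Tessera \cite{HMT} record monotonicity under regular maps as open, even for maps $T_3^3\to\mathbb H^3\times\mathbb H^3$, where $T_3$ is the trivalent tree. The first step of our argument settles this.

\begin{cori}\label{cor:rank}
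Let $S$ and $S'$ be products of symmetric spaces of non-compact type and thick Euclidean buildings of bounded geometry with cocompact affine Weyl group. If there is a regular map $S\to S'$, then $\operatorname{rank}S\leq\operatorname{rank}S'$.
\end{cori}

\subsection{Outline of paper and proofs}
Section \ref{sec:prelim} collects background and two lemmas on distance formula sums. Section \ref{sec:main} states Theorem \ref{thm:main} and derives the applications of it and of Theorem \ref{thm:extra}. These two theorems are proved in Sections \ref{sec:counting} and \ref{sec:proofs}.

As in \cite{HuS,HS}, we start from the fact that a regular map cannot send exponentially many points into a set of much smaller size. Hagen and Sisto use this to build a flat one dimension at a time. We choose all $k$ geodesics at random, so that the estimate applies to every direction at once. We also choose the basepoint at random and pass to a limit, in the spirit of Furstenberg's work on trees \cite{Fur} and of the couplings in \cite{DKLMT}. This gives a stationary random lipschitz map from $\Z^k$ to an ultrapower of $X$.

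Theorem \ref{thm:ergodic} is a multiplicative ergodic theorem for such maps. It says that linear progress occurs in finitely many pairwise orthogonal domains, at a rate given by a linear form in each, and that large projections to the other domains are negligible. Its proof begins by imitating Raghunathan's proof of Oseledets' theorem \cite{Rag}, with sums of the $j$ largest projections in place of exterior powers. A different ergodic theorem for mapping class groups, concerning lengths of curves, is in \cite{Kar}. Counting then shows that the forms belonging to domains with large tripods span $(\R^k)^*$, which is Theorem \ref{thm:main}.

For $H\leq\MCG(\Sigma)$, the domains of linear progress are disjoint subsurfaces. There are only countably many such collections, so recurrence produces many elements of $H$ that preserve one of them. A second count finds commuting free groups in this stabiliser. This step is reminiscent of Kida's reduction of measured equivalence relations, which he used to bound products of free groups in the setting of measure equivalence \cite{Kid}.

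\subsection{Problems}
Our invariants do not distinguish mapping class groups of equal complexity. In particular, we do not decide whether $\MCG(\Sigma_{g-1,3})$ coarsely embeds in $\MCG(\Sigma_g)$, a case raised in \cite{HS}.

\begin{problem}
Suppose that $\xi(\Sigma')=\xi(\Sigma)\geq4$. Is every coarse embedding $\MCG(\Sigma')\to\MCG(\Sigma)$ a quasi-isometry?
\end{problem}

\begin{problem}
Does Theorem \ref{thm:subgroups} hold for subgroups of $\mathrm{Out}(F_n)$?
\end{problem}

\section{Preliminaries}\label{sec:prelim}

Graphs are connected and are identified with their vertex sets. Apart from curve graphs, they have bounded degree. A graph $Y$ has \emph{exponential growth} if $\limsup_r\frac1r\log\sup_y|B(y,r)|>0$. Products carry the supremum metric, and $|t|$ is the supremum norm of $t\in\R^k$. Gromov products are written $(x\mid y)_z$. We put $[a]_K=a$ if $a\geq K$, and $[a]_K=0$ otherwise. For $a,b,b'\geq0$,
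\begin{equation}\label{eq:threshold}
a\leq b+b'\quad\Longrightarrow\quad[a]_K\leq2[b]_{K/2}+2[b']_{K/2}.
\end{equation}

\subsection{HHSs of bounded geometry}
Let $(X,\mathfrak S)$ be an HHS of bounded geometry. After a quasi-isometry, $X$ is a graph of bounded degree. For $x\neq y$, let $d_U(x,y)$ be the diameter of $\pi_U(x)\cup\pi_U(y)$ rounded up to an integer, and put $d_U(x,x)=0$. Two distinct domains are nested, orthogonal or transverse, and these cases are exclusive. For a sufficiently large integer $E$, the following hold by \cite[Definition 1.1, Lemma 2.1, Theorem 4.5]{BHS2}.

\begin{itemize}
\item[(H1)] Each $d_U$ is a pseudometric with $d_U\leq Ed$, and it satisfies the four-point hyperbolicity condition with constant $E$.
\item[(H2)] Chains of nested domains, and pairwise orthogonal families, have at most $E$ elements.
\item[(H3)] If $U$ and $V$ are transverse, then $X$ is the union of a set of $d_U$--diameter at most $E$ and a set of $d_V$--diameter at most $E$.
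\item[(H4)] If $V\propnest U$ and $d_V(x,y),d_V(z,w)\geq E$, then
\[d_U(x,z)+d_U(y,w)\leq d_U(x,y)+d_U(z,w)+E.\]
\item[(H5)] Given $x,y$ and $W$, there are at most $Ed_W(x,y)+E$ domains properly nested in $W$, called its \emph{children}, such that each $U\propnest W$ with $d_U(x,y)\geq E$ is nested in a child.
\item[(H6)] There is $C_0$ such that $\sigma(x,y):=\sum_U[d_U(x,y)]_E$ satisfies $\sigma\leq C_0d$ and $d\leq C_0\sigma+C_0$.
\end{itemize}

Here (H3) is consistency, (H5) is the large links axiom, and (H6) is the distance formula. For (H4), consistency and bounded geodesic image put $\rho^V_U$ uniformly close to both geodesics $[\pi_U(x),\pi_U(y)]$ and $[\pi_U(z),\pi_U(w)]$, and one applies the triangle inequality through $\rho^V_U$.

A domain $U$ is \emph{relevant} for $x,y$ if $d_U(x,y)\geq E$. The \emph{level} of $U$ is the largest cardinality of a chain with greatest element $U$. It lies in $\{1,\dots,E\}$. We write
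\[\sigma^K_W(x,y)=\sum_{U\nest W}[d_U(x,y)]_K,\]
omitting $K$ when $K=E$ and omitting $W$ when it is the maximal domain.

\begin{defn}
A domain $U$ is \emph{$R$--visible} from $x$ if it is relevant for $x,y$ for some $y$ with $d(x,y)\leq R$. It is \emph{$(R,\tau)$--branching} in $A\subseteq X$ if $A$ contains a $\tau$--tripod for $d_U$ such that $U$ is $R$--visible from each of its three points.
\end{defn}

By (H6) and bounded degree, the number of domains that are $R$--visible from a point is bounded in terms of $R$.

\subsection{Distance formula sums}
The next two lemmas use only (H1)--(H6).

\begin{lem}\label{lem:chain}
Let $x_0,\dots,x_M\in X$ satisfy $d(x_j,x_{j+1})\leq r$, let $\mathcal V\subseteq\mathfrak S$, and let $K\geq2E(r+2)$. Then
\[\sum_{U\in\mathcal V}[d_U(x_0,x_M)]_K\leq2E^2\sum_{j<M}\sup_{U\in\mathcal V}d_U(x_j,x_{j+1}).\]
\end{lem}

\begin{proof}
Call $U$ \emph{active} at $j$ if the pairwise $d_U$--distances between $x_0,x_j,x_M$ all exceed $E$. By (H3), two domains active at $j$ are not transverse. Those of a given level are therefore pairwise orthogonal, so at most $E^2$ domains are active at $j$.

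Suppose that $d_U(x_0,x_M)\geq K$. Let $a$ be the last index with $d_U(x_0,x_a)\leq E$, and let $b$ be the first index after $a$ with $d_U(x_b,x_M)\leq E$. Then $U$ is active at each $j$ with $a<j<b$, and
\[d_U(x_0,x_M)\leq E(r+2)+\sum_{a<j<b}d_U(x_j,x_{j+1}).\]
The first term on the right is at most half of the left side. So $d_U(x_0,x_M)$ is at most twice the sum of $d_U(x_j,x_{j+1})$ over the $j$ at which $U$ is active. Now sum over $U$.
\end{proof}

A \emph{decay function} is a map $\eta:[E,\infty)\to[0,\infty]$ that tends to $0$ at infinity.

\begin{lem}\label{lem:decay}
For every decay function $\eta$ and $\epsilon>0$ there is $\delta>0$ with the following property. If $r\geq1/\delta$ and $\sigma_W^K(x,y)\leq(\eta(K)+\delta)r$ for all $K\geq E$, then $\sigma_W(x,y)\leq\epsilon r$.
\end{lem}

\begin{proof}
Let $s_i$ be the part of $\sigma_W(x,y)$ coming from domains of level at least $i$. We first prove a form of the usual passing-up principle: the number of relevant $U\nest W$ of level $i$ is at most $C_1(1+s_{i+1})$, where $C_1\geq1$ depends only on $E$.

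Fix a choice of children for every domain. If $U\propnest W$ is relevant, (H5) gives a chain $W=W_0,\dots,W_n=U$, with $n<E$, in which each term is a child of the previous one. Let $V$ be the last relevant domain among $W_0,\dots,W_{n-1}$, or let $V=W$ if there is none. Given $V$, there are at most $Ed_V(x,y)+E$ choices for the next term, and at most $E^2+E$ for each later term. Moreover, $V$ is either relevant and of higher level than $U$, or equal to $W$ and not relevant. Summing over $V$ gives the bound.

It follows that, for all $K\geq E$,
\[s_i\leq s_{i+1}+KC_1(1+s_{i+1})+\sigma_W^K(x,y).\]
Put $\epsilon_1=\epsilon$. Given $\epsilon_i$, choose $K_i\geq E$ with $\eta(K_i)\leq\epsilon_i/4$, and put $\epsilon_{i+1}=\epsilon_i/(8C_1K_i)$. Let $\delta=\epsilon_{E+1}$. We have $s_{E+1}=0$. If $s_{i+1}\leq\epsilon_{i+1}r$ then, since $1\leq\delta r\leq\epsilon_{i+1}r$,
\[s_i\leq3C_1K_i\epsilon_{i+1}r+(\epsilon_i/4+\epsilon_i/8)r\leq\epsilon_ir.\]
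By downward induction, $\sigma_W(x,y)=s_1\leq\epsilon r$.
\end{proof}

\subsection{Mapping class groups}
Let $G=\MCG(\Sigma)$, with word length $|\cdot|$. Subsurface projections of the translates of a fixed marking make $G$ an HHS, with $d_{gU}(gx,gy)=d_U(x,y)$; see \cite{MM} and \cite[Section 11]{BHS2}. The domains with unbounded $\mathcal CU$ are the connected essential subsurfaces other than pants, annuli included. Orthogonal domains are disjoint.

Let $G^\circ$ be the kernel of the action on $H_1(\Sigma;\Z/3)$. The \emph{pieces} of a possibly empty multicurve $\alpha$ are the components of $\Sigma-\alpha$ other than pants, viewed as punctured surfaces. A subgroup of $\MCG(W)$ is \emph{non-elementary} if it contains two independent pseudo-Anosov elements. We use the following facts.

\begin{itemize}
\item[(M1)] If $A\leq G^\circ$ preserves $\alpha$, then it fixes each oriented curve of $\alpha$ and each complementary component $W$. The restriction $\rho_W:A\to\MCG(W)$ has torsion-free image, hence trivial image if $W$ is a pair of pants \cite[Chapter 1]{Iva}. A mapping class that fixes each oriented curve of $\alpha$ and has all restrictions trivial is a multitwist about $\alpha$ \cite[Proposition 3.20]{FM}.
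\item[(M2)] A subgroup of $G^\circ$ either contains $F_2$ or is free abelian of rank at most $\xi(\Sigma)$ \cite{BLM,Iva}. Abelian subgroups are undistorted \cite{FLM,HHP}.
\item[(M3)] A torsion-free subgroup of $\MCG(W)$ that preserves no non-empty multicurve is cyclic or non-elementary \cite{Iva}.
\item[(M4)] $\MCG(W)$ acts acylindrically on $\mathcal CW$ \cite{Bow,BHS1}. In particular, a non-elementary subgroup has finite centraliser, and its infinite normal subgroups are non-elementary \cite{Osi}.
\item[(M5)] Fix $\alpha$ and a piece $W$. There is $C$ such that $|\rho_W(h)|\leq C\sigma_W(1,h)+C$ for all $h\in G^\circ$ preserving $\alpha$. This is the distance formula \cite{MM} for $\MCG(W)$.
\end{itemize}

Since $F_2$ has trivial centre, pairwise commuting copies of $F_2$, together with an abelian group commuting with all of them, always generate their direct product.

\section{Main theorem and consequences}\label{sec:main}

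A \emph{box of radius $r$} in $Y_1\times\dots\times Y_k$ is a product of $k$ geodesics, parametrised by $\{-r,\dots,r\}^k$.

\begin{thm}\label{thm:main}
Let $(X,\mathfrak S)$ be an HHS of bounded geometry, let $Y$ be a product of $k\geq1$ graphs of exponential growth, and let $f:Y\to X$ be regular. There are a constant $R$, a decay function $\eta$, and a basis $\ell_1,\dots,\ell_k$ of $(\R^k)^*$ with the following property. For each $m\geq1$ there are a box $q_m$ in $Y$ of radius $r_m\geq m$ and pairwise orthogonal domains $U_1^m,\dots,U_k^m$ such that $f_m=f\circ q_m$ satisfies, for all $i,s,t$:
\begin{enumerate}
\item $\bigl|d_{U_i^m}(f_m(s),f_m(t))-|\ell_i(t-s)|\bigr|\leq r_m/m$;
\item $\sum_{V\propnest U_i^m}[d_V(f_m(s),f_m(t))]_K\leq\eta(K)r_m$ for all $K\geq E$;
\item $U_i^m$ is $R$--visible from $f_m(0)$ and is $(R,m)$--branching in $f(Y)$.
\end{enumerate}
\end{thm}

To compare this with \cite[Theorem 3.1]{HS}, note that by (1) the rescaled projections of the boxes converge to a linear isomorphism. This takes the place of the bilipschitz gate map there. By Lemma \ref{lem:decay}, item (2) makes $\sigma_V$ uniformly sublinear for $V\propnest U_i^m$, which is the condition on nested domains in the definition of a standard flat. Item (3) takes the place of the factored space.

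In the rest of this section we assume Theorems \ref{thm:extra} and \ref{thm:main}.

\subsection{General HHS corollaries}
Corollary \ref{cor:HHS} is immediate from Theorem \ref{thm:main}(3).

\begin{proof}[Proof of Corollary \ref{cor:HHG}]
We may take the projections to be exactly equivariant \cite[Section 2.1]{DHS}. Apply Theorem \ref{thm:main}, and translate the $m$th configuration so that $f_m(0)=1$. Only finitely many domains are $R$--visible from $1$, so along a subsequence $U_i^m=U_i$ does not depend on $m$.

Fix $i$, and write $U=U_i$. For any $R'$, if $U$ is $R'$--visible from $x$ then $x^{-1}U$ belongs to a fixed finite set. Such points $x$ thus lie in finitely many right cosets of $\stab(U)$, and so within bounded distance of $\stab(U)$. By (3), an orbit of $\stab(U)$ in $\mathcal CU$ contains $\tau$--tripods for all $\tau$.

Next we find a loxodromic element. Let $L$ be a lipschitz constant for $f$. Choose a coordinate vector $u$ with $a=|\ell_i(u)|>0$, and an integer $n>2E/a$. Suppose that $U$ is not $Ln$--visible from $f_m(ju)$ for any $j$ in some interval of length $pn$. The $d_U$--distance between the endpoints is then at most $pE$, while by (1) it is at least $2pE-r_m/m$. Hence $p=o(r_m)$. Taking visible points near the parameters $\pm r_mu$, we obtain $g_m,h_m\in\stab(U)$ such that $d_U(1,g_m)$ and $d_U(1,h_m)$ are $ar_m+o(r_m)$, while $d_U(g_m,h_m)=2ar_m+o(r_m)$. For large $m$, both displacements exceed twice the Gromov product by an arbitrarily large amount. One of $g_m,h_m,g_mh_m$ is therefore loxodromic \cite[Chapitre 9, Lemme 2.3]{CDP}.

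An action on a hyperbolic space with a loxodromic element either has orbits quasi-isometric to a line, or has a free subsemigroup of rank two whose orbit map is a quasi-isometric embedding \cite[Section 3]{CCMT}. The tripods exclude the first case. We obtain a lipschitz map $\phi_i:F_2\to G$ such that $\pi_{U_i}\circ\phi_i$ is a quasi-isometric embedding.

Finally, compose $\phi_i$ with the gate to the factor $F_{U_i}$ of the standard product region, and apply the standard map $\prod_iF_{U_i}\to G$ \cite[Section 5]{BHS2}. The resulting map $F_2^k\to G$ is coarsely lipschitz. Its projection to $\prod_i\mathcal CU_i$ is at bounded distance from $\prod_i\pi_{U_i}\circ\phi_i$, so it is a quasi-isometric embedding.
\end{proof}

\subsection{Mapping class group applications}
The next lemma is a routine consequence of Ivanov's structure theory.

\begin{lem}\label{lem:supports}
Let $A_1\times\dots\times A_k\leq\MCG(\Sigma)$, with each $A_i$ free and non-abelian. There are a multicurve $\alpha$, disjoint non-empty sets $J_1,\dots,J_k$ of pieces of $\alpha$, and subgroups $B_i\leq A_i\cap G^\circ$ preserving $\alpha$, such that $\rho_W(B_i)$ is non-elementary for $W\in J_i$ and trivial for all other $W$.

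If no $J_i$ consists of a single one-holed torus, then $2k\leq|\chi(\Sigma)|$.
\end{lem}

\begin{proof}
Replace $A_i$ by $A_i\cap G^\circ$. Let $\alpha$ be a maximal multicurve preserved by $A=\prod_iA_i$. Put $B_i=[A_i,A_i]$, and let $J_i$ be the set of pieces $W$ with $\rho_W(B_i)\neq1$. Since $B_i$ is not abelian, $J_i$ is non-empty by (M1).

Let $W\in J_i$. Then $\rho_W(A)$ is not abelian, so it is non-elementary by (M3). Its normal subgroup $\rho_W(B_i)$ is infinite, and hence non-elementary by (M4). For $j\neq i$, the torsion-free group $\rho_W(A_j)$ centralises $\rho_W(B_i)$, so it is trivial. Thus the $J_i$ are disjoint. The last assertion holds because every piece has $\chi\leq-1$, with equality only for one-holed tori.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:subgroups}]
All five conditions are unaffected by passing to a finite-index subgroup, so assume that $H\leq\MCG(\Sigma)$. The implications $(4)\Rightarrow(3)\Rightarrow(2)\Rightarrow(1)$ are clear, and $(1)\Rightarrow(5)$ is Theorem \ref{thm:extra} with $Z$ trivial.

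Assume (5), apply Lemma \ref{lem:supports}, and pick $W_i\in J_i$. By ping-pong, $B_i$ contains a copy $C_i$ of $F_2$ whose orbit map to $\mathcal CW_i$ is a quasi-isometric embedding. For $j\neq i$ the group $C_j$ acts trivially on $\mathcal CW_i$. So the orbit map $\prod_iC_i\to\prod_i\mathcal CW_i$ is a quasi-isometric embedding. Projections are lipschitz, so $\prod_iC_i$ is undistorted in $\MCG(\Sigma)$, and hence in $H$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:handlebody}]
View the handlebody $V$ as a thickening of a $4$--valent graph with $g-1$ vertices. The meridians dual to the edges cut $\Sigma_g$ into $g-1$ four-holed spheres, in which every curve bounds a disc of $V$. Twists about two intersecting curves in each sphere generate a copy of $F_2^{g-1}$ in the handlebody group.

Conversely, apply Lemma \ref{lem:supports} to a copy of $F_2^k$ in the handlebody group. It suffices to exclude the case $J_i=\{W\}$ with $W$ a one-holed torus. In that case, choose $b\in B_i$ with $\rho_W(b)$ pseudo-Anosov. By (M1), $b$ is the product of a mapping class supported in $W$ and a multitwist about $\alpha$. Its characteristic polynomial on $H_1(\Sigma_g;\mathbb Q)$ is therefore $P(x)(x-1)^{2g-2}$, where $P(x)=x^2-nx+1$ for an integer $n$ with $|n|>2$. The polynomial $P$ is irreducible, and its roots are inverse to each other.

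On the other hand, $b$ preserves the Lagrangian subspace
\[\mathcal L=\ker\bigl(H_1(\Sigma_g;\mathbb Q)\to H_1(V;\mathbb Q)\bigr),\]
and the quotient by $\mathcal L$ is dual to $\mathcal L$. Now $P$ divides the characteristic polynomial of $b$ on one of these two spaces, so by duality it divides both. Hence $P^2$ divides $P(x)(x-1)^{2g-2}$, a contradiction.
\end{proof}

\begin{remark}
It is suggested in \cite{HS} that one might prove the conjecture by showing that one-holed tori are incompatible with the handlebody group, in the sense defined there. They are not. If $\phi$ is a pseudo-Anosov map of a one-holed torus $T$, then $\phi\times\mathrm{id}$ is a homeomorphism of the genus two handlebody $T\times[0,1]$ that makes linear progress in $\mathcal C(T\times\{0\})$. Attaching handles along $\partial T\times[0,1]$ gives examples in every higher genus.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:braids}]
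By the Birman exact sequence \cite{FM}, $B_n(\Sigma_g)$ is the kernel of $\MCG(\Sigma_{g,n})\to\MCG(\Sigma_g)$. Take a pants decomposition of $\Sigma_g$, and put one marked point in each of $\min\{n,2g-2\}$ pants. Place the remaining points, except at most one, in pairs in disjoint annuli parallel to a pants curve. In each marked pair of pants or annulus, pushing one marked point gives a copy of $F_2$. These copies commute, and there are $\min\{n,g-1+\lfloor n/2\rfloor\}$ of them.

Conversely, let $F_2^k\leq B_n(\Sigma_g)$. The homology of a one-holed torus injects in $H_1(\Sigma_g)$, on which braids act trivially. So in Lemma \ref{lem:supports} no $J_i$ contains a one-holed torus, and $2k\leq2g-2+n$.

It remains to show that $k\leq n$. Forgetting points one at a time gives a normal series of length $n$ for the pure braid group, whose quotients are free groups or $\pi_1(\Sigma_g)$. In such a quotient, a non-abelian subgroup has trivial centraliser. Under a homomorphism from $F_2^j$ to such a quotient, at most one factor therefore has non-abelian image, and the kernel contains $F_2^{j-1}$. Induction along the series gives $k\leq n$.
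\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:complexity}]
Write $\xi=\xi(\Sigma)$ and $\xi'=\xi(\Sigma')$, and suppose that $\xi'>\xi$. The largest number of disjoint subsurfaces of positive complexity in $\Sigma$ is $\lceil\xi/2\rceil$ \cite[Lemma 3.7]{HS}. Put $k=\lceil\xi'/2\rceil$. By Lemma \ref{lem:supports}, $\MCG(\Sigma)$ does not contain $F_2^{k+1}$.

Choose $k$ disjoint subsurfaces of complexity one in $\Sigma'$, and a pants decomposition containing their boundaries. Exactly $\xi'-k$ of its curves are not interior to these subsurfaces. Twists about those curves, together with a free group on each subsurface, generate $F_2^k\times\Z^{\xi'-k}$. By Theorem \ref{thm:extra}, $\MCG(\Sigma)$ contains $F_2^k\times\Z^l$ for some $l\geq\xi'-k$. It then contains $\Z^{\xi'}$, contrary to (M2).
\end{proof}

\section{Counting}\label{sec:counting}

From now on, $f:Y_1\times\dots\times Y_k\times Z\to X$ is an $L$--lipschitz map to a graph, with fibres of cardinality at most $\kappa$. The graphs $Y_i$ have exponential growth, and $Z$ is a finitely generated amenable group, possibly trivial. We let $\Delta\geq2$ bound all degrees, so that balls of radius $r$ in $X$ have at most $\Delta^{r+1}$ points.

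\subsection{Random boxes}
We begin with trees, where the idea is simplest.

\begin{prop}\label{prop:trees}
If $f:T_3^k\to X$ is regular, then some asymptotic cone of $X$ contains a bilipschitz copy of $[0,1]^k$.
\end{prop}

\begin{proof}
Choose independently $k$ uniformly random geodesics of length $N$ from a root of $T_3$, and let $q:\{0,\dots,N\}^k\to T_3^k$ be their product. Given $s\neq t$, exchange them if necessary so that $t_i-s_i=|t-s|$ for some $i$. Conditionally on $q(s)$, each value of $q(t)$ has probability at most $2^{-|t-s|}$. Choose $\epsilon$ with $\Delta^\epsilon=\sqrt2$. Then
\[\Prob\bigl(d(fq(s),fq(t))\leq\epsilon|t-s|\bigr)\leq\kappa\Delta\,2^{-|t-s|/2}.\]
There are at most $(N+1)^{2k}$ pairs. So for large $N$, some $q$ satisfies $d(fq(s),fq(t))>\epsilon|t-s|$ whenever $|t-s|\geq\sqrt N$. Rescale by $N$ and take an ultralimit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rank}]
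Let $k=\operatorname{rank}S$. By \cite[Theorem 1.1]{BN}, $T_3^k$ quasi-isometrically embeds in $S$. By Proposition \ref{prop:trees}, an asymptotic cone of $S'$ contains a $k$--cube. This cone is a Euclidean building of the same rank as $S'$, and it contains no cube of larger dimension \cite{KL}.
\end{proof}

A general graph of exponential growth need not branch everywhere. A version of Pliss' lemma \cite{Pli} shows that a positive proportion of starting times is still usable.

\begin{lem}\label{lem:pliss}
Let $Y$ have exponential growth and degree at most $\Delta$. There is $c>0$ with the following property. For every $N\geq1$ there are a finite set $\mathcal G$ of geodesics $q:\{0,\dots,N\}\to Y$ and a set of \emph{good} pairs $(q,s)\in\mathcal G\times\{0,\dots,N-1\}$ such that:
\begin{enumerate}
\item the proportion of good pairs is at least $c$;
\item for $q$ uniform in $\mathcal G$, all $0\leq s<s'\leq N$ and all $y,y'\in Y$,
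\[\Prob\bigl((q,s)\text{ is good},\ q(s)=y,\ q(s')=y'\bigr)\leq e^{-c(s'-s)}\,\Prob(q(s)=y).\]
\end{enumerate}
\end{lem}

\begin{proof}
The maximal cardinality of a sphere of radius $N$ is submultiplicative in $N$. By Fekete's lemma and exponential growth, there is $h>0$ such that for every $N$ some sphere of radius $N$ has at least $e^{hN}$ points. Choose a geodesic spanning tree rooted at its centre, and let $\mathcal G$ consist of the paths in this tree from the centre to the sphere.

Let $w(y)$ be the probability that $q$ passes through $y$, and put $a_s=\log\bigl(w(q(s))/w(q(s+1))\bigr)\geq0$. Then $\sum_{s<N}a_s\geq hN$. Call $(q,s)$ good if
\[a_s+\dots+a_{s'-1}\geq h(s'-s)/2\quad\text{whenever }s<s'\leq N.\]
If the event in (2) is non-empty, then its probability is at most $w(y')\leq e^{-h(s'-s)/2}w(y)$.

For fixed $q$, work from left to right to partition $\{0,\dots,N-1\}$ into good singletons and intervals on which the average of $a_s$ is less than $h/2$. This shows that the sum of $a_s$ over good $s$ is at least $hN/2$. Conditionally on $q(s)$, there are at most $\Delta$ choices for $q(s+1)$, and a choice of probability $p$ gives $a_s=-\log p$. Since $p\log^2p\leq1$, the mean of $a_s^2$ is at most $\Delta$. By the Cauchy--Schwarz inequality, the proportion of good pairs is at least $h^2/(4\Delta)$. Take $c=\min\{h/2,h^2/(4\Delta)\}$.
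\end{proof}

\subsection{A stationary limit}\label{subsec:limit}
Let $\Gamma=\Z^k\times Z$, with length $|(t,z)|=\max\{|t|,|z|\}$. Fix $c$ that works in Lemma \ref{lem:pliss} for every $Y_i$, and let $\mathcal G_N$ be the product of the $k$ resulting sets of geodesics. Extend each geodesic to $\Z$ by making it constant before time $0$ and after time $N$. Define
\[\Omega_N=\mathcal G_N\times\Z^k\times Z,\qquad f^N(q,s,z)=f(q(s),z).\]
The group $\Gamma$ acts on $\Omega_N$ by $(t,g)\cdot(q,s,z)=(q,s+t,zg^{-1})$. Let $(\Phi_N)$ be a right F\o lner sequence for $Z$, and let $\mu_N$ be the uniform probability measure on $\mathcal G_N\times\{0,\dots,N-1\}^k\times\Phi_N$.

Fix a non-principal ultrafilter $\mathfrak u$, and let $\Omega$ be the ultraproduct of the $\Omega_N$. An \emph{internal} set is an ultraproduct of subsets $A_N\subseteq\Omega_N$. Assigning to it the mass $\lim_{\mathfrak u}\mu_N(A_N)$ extends uniquely to a countably additive probability measure $\mu$ on the $\sigma$--algebra generated by the internal sets \cite{Loeb}. The measures $\mu_N$ are asymptotically invariant, so $\Gamma$ preserves $\mu$.

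Let $\mathbf X$ be the ultrapower of $X$, \emph{without rescaling}. The $f^N$ induce a map $\ff:\Omega\to\mathbf X$ with
\begin{equation}\label{eq:lip}
d(\ff(\omega),\ff(\gamma\omega))\leq L|\gamma|.
\end{equation}
For almost every $\omega=(q_N,s_N,z_N)_N$, the point $s_N$ lies in $[0,N]^k$ and its distance from the boundary tends to infinity along $\mathfrak u$. We discard the other $\omega$. Then $\gamma\mapsto\ff(\gamma\omega)$ is at most $\kappa$--to--one.

Let $\Omega_{\rm good}$ be the internal set on which all $k$ pairs $(q_i,s_i)$ are good. It has measure at least $c^k$. A relation between points of $\mathbf X$ is said to hold if it holds for their representatives for $\mathfrak u$--almost every $N$.

\begin{prop}\label{prop:escape}
Let $S_r(x)\subseteq X$, for $r\in\mathbb N$ and $x\in X$, satisfy $\sup_x|S_r(x)|\leq e^{cr/4}$ for all large $r$. Let $\Omega'\subseteq\Omega_{\rm good}$ be measurable. For almost every $\omega\in\Omega'$ and every unit vector $v\in\R^k$, there is a sequence $t_m\in\Z^k$ such that
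\[|t_m|\to\infty,\quad t_m/|t_m|\to\pm v,\quad t_m\omega\in\Omega',\quad\ff(t_m\omega)\notin S_{|t_m|}(\ff(\omega)).\]
\end{prop}

\begin{proof}
Let $\mathcal K=\{t\in\Z^k:\max_it_i\geq|t|/2\}$. Take $t\in\mathcal K$ with $r=|t|$ large, and fix $(s,z)$ with $s,s+t\in[0,N-1]^k$. For each $y\in\prod_iY_i$, at most $\kappa e^{cr/4}$ points $y'$ satisfy $f(y',z)\in S_r(f(y,z))$. Apply Lemma \ref{lem:pliss}(2) in a coordinate where $t_i\geq r/2$. The coordinates are independent, so
\[\Prob\bigl(\text{all }(q_i,s_i)\text{ are good},\ q(s)=y,\ q(s+t)=y'\bigr)\leq e^{-cr/2}\,\Prob(q(s)=y).\]
Sum over $y'$ and $y$, and average over $(s,z)$. The proportion of excluded $s$ tends to $0$ as $N\to\infty$, so
\[\mu\{\omega\in\Omega_{\rm good}:\ff(t\omega)\in S_{|t|}(\ff(\omega))\}\leq\kappa e^{-c|t|/4}.\]
By the Borel--Cantelli lemma, almost every $\omega$ belongs to this set for only finitely many $t\in\mathcal K$.

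By Poincar\'e recurrence, for almost every $\omega\in\Omega'$ and every $u\in\Z^k$ there are infinitely many $M\geq1$ with $(Mu)\omega\in\Omega'$. Change the sign of $v$ if necessary so that $\max_iv_i=1$. Choose $u_m\in\mathcal K-\{0\}$ with $u_m/|u_m|\to v$, and let $t_m$ be a suitable large multiple of $u_m$.
\end{proof}

\subsection{Domains that do not branch}
Suppose from now on that $(X,\mathfrak S)$ is an HHS. Branching always refers to the image $A$ of $f$. The following count plays the role of \cite[Proposition 4.2]{HS}.

\begin{lem}\label{lem:count}
Fix $R,\tau\geq1$ and a decay function $\eta$. Given $\delta>0$ and $x\in A$, let $S_r(x)$ be the set of $y\in A$ with $d(x,y)\leq Lr$ for which there is $\mathcal T\subseteq\mathfrak S$ such that:
\begin{itemize}
\item each $U\in\mathcal T$ is $R$--visible from $x$ and from $y$, and is not $(R,\tau)$--branching;
\item $\sum_{U\notin\mathcal T}[d_U(x,y)]_K\leq(\eta(K)+\delta)r$ for all $K\geq E$.
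\end{itemize}
Put $S_r(x)=\emptyset$ for $x\notin A$. If $\delta$ is small enough, then $\sup_x|S_r(x)|\leq e^{cr/4}$ for all large $r$.
\end{lem}

\begin{proof}
Let $n$ bound the number of domains that are $R$--visible from a point. Given $x$, there are at most $2^n$ choices of $\mathcal T$. Fix one.

For $U\in\mathcal T$ and an integer $0\leq j\leq ELr$, consider the points $y\in A$ from which $U$ is $R$--visible and with $d_U(x,y)=j$. We claim that they are covered by two sets of $d_U$--diameter at most $6\tau$. This is clear if $j\leq3\tau$, so let $j>3\tau$. Suppose that two such points satisfy $d_U(y,y')\geq2\tau$. In the triple $x,y,y'$, the Gromov products at $y$ and $y'$ are at least $\tau$. The one at $x$ must then be less than $\tau$, so $2j-2\tau<d_U(y,y')\leq2j$. Three such points that are pairwise $2\tau$--separated would have all Gromov products greater than $j-2\tau>\tau$, which is impossible. Thus two balls of radius $2\tau$ suffice.

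We can therefore divide $S_r(x)$ into at most $2^n(2ELr+2)^n$ classes so that any $y,y'$ in one class have the same $\mathcal T$, and $d_U(y,y')\leq6\tau$ for $U\in\mathcal T$. By \eqref{eq:threshold},
\[\sigma^K(y,y')\leq4(\eta(K/2)+\delta)r\quad\text{for }K>\max\{6\tau,2E\}.\]
Choose $\epsilon$ with $\Delta^{C_0\epsilon}=e^{c/8}$. For small $\delta$ and large $r$, Lemma \ref{lem:decay} and (H6) give $d(y,y')\leq C_0\epsilon r+C_0$. So there are polynomially many classes, each of cardinality $O(e^{cr/8})$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:extra}}\label{sec:proofs}

We keep the notation of Section \ref{subsec:limit}. Let $\bS$ be the ultrapower of $\mathfrak S$. For $U\in\bS$ and points of $\mathbf X$ at finite distance, $d_U$ is an ordinary integer. By \L o\'s's theorem, (H1)--(H6) hold for $\bS$ on each set of points of $\mathbf X$ at pairwise finite distance. Hence so do Lemmas \ref{lem:chain} and \ref{lem:decay}.

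Measurability is handled as follows. For fixed $\gamma,\gamma'\in\Gamma$, the domains relevant for $f^N(\gamma\omega),f^N(\gamma'\omega)$ can be listed by boundedly many maps $\Omega_N\to\mathfrak S$, by (H6). Their ultraproducts give countably many maps $\Omega\to\bS$, which list every domain relevant for two points of $\ff(\Gamma\omega)$. Using this list, all events below are obtained from internal sets by countable unions, intersections and complements.

\subsection{An ergodic theorem}
When $\omega$ is understood, we write $d_U(s,t)$ for $d_U(\ff(s\omega),\ff(t\omega))$, where $s,t\in\Z^k$.

\begin{thm}\label{thm:ergodic}
There is a sequence of integers $\bar r_j\to\infty$ such that, for almost every $\omega$, there are linear forms $\ell_U$ on $\R^k$, indexed by $U\in\bS$, with the following properties. Put
\[\mathcal U(\omega)=\{U:\ell_U\neq0\},\qquad e(s,t)=\sup_U\bigl|d_U(s,t)-|\ell_U(t-s)|\bigr|.\]
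\begin{itemize}
\item[(i)] $e(0,t)=o(|t|)$, and $|\ell_U|$ depends only on $U$ and the orbit $\Gamma\omega$.
\item[(ii)] $\max\{e(s,t):|s|,|t|\leq\bar r_j\}=o(\bar r_j)$.
\item[(iii)] The elements of $\mathcal U(\omega)$ are pairwise orthogonal. In particular, there are at most $E$ of them.
\item[(iv)] The function
\[\theta_\omega(K)=\sup_{t\neq0}\frac1{|t|}\sum_{U\notin\mathcal U(\omega)}[d_U(0,t)]_K\]
is a decay function.
\end{itemize}
\end{thm}

\begin{proof}
\textbf{Convergence in one direction.} Fix $u\in\Z^k-\{0\}$, and put $b_U(M)=d_U(0,Mu)/M$. We show that almost surely $b_U(M)$ converges as $M\to\infty$, uniformly in $U$.

For $j\geq1$, the function $D_j(s,t)=\max_{|\mathcal V|\leq j}\sum_{U\in\mathcal V}d_U(s,t)$ is a pseudometric bounded by $jEL|t-s|$. By Kingman's subadditive ergodic theorem, $D_j(0,Mu)/M$ converges almost surely. Taking differences, the $j$th largest of the numbers $b_U(M)$ converges to some $a_j$; we pad the list with zeros if it is finite. By (H6), $a_j\leq C_0L|u|/j$. So the $a_j$ decrease to $0$.

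Let $b>0$ be different from every $a_j$. Then $b>a_1$, or $a_j>b>a_{j+1}$ for some $j$. In either case there is a neighbourhood of $b$ that, for all large $M$, contains none of the $b_U(M)$. Also $|b_U(M+1)-b_U(M)|\leq2EL|u|/M$. So after some time independent of $U$, no sequence $b_U$ crosses $b$. Applying this to finite, arbitrarily dense sets of values $b$ in $[0,EL|u|]$ shows that the sequences $b_U$ are uniformly Cauchy. Call their limits $\lambda_U(u)$, and put $\lambda_U(0)=0$.

\textbf{Convergence in all directions.} The function $\lambda_U$ is $EL$--lipschitz and satisfies $\lambda_U(nu)=n\lambda_U(u)$ for $n\geq1$. It thus extends to a positively homogeneous $EL$--lipschitz function on $\R^k$. Since $\Z^k$ is central in $\Gamma$, \eqref{eq:lip} shows that replacing $\omega$ by $\gamma\omega$ changes $d_U(0,Mu)$ by at most $2EL|\gamma|$. So $\lambda_U$ depends only on the orbit of $\omega$. For now, define $e$ with $\lambda_U$ in place of $|\ell_U|$. It is $2EL$--lipschitz in each variable, and $e(s,t)$ has the same distribution as $e(0,t-s)$.

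Given $\epsilon>0$, choose a finite set $Q_\epsilon\subseteq\Z^k-\{0\}$ whose directions are $\epsilon/2$--dense in the unit sphere. For each fixed $n\geq1$, every sufficiently long $t$ satisfies
\begin{equation}\label{eq:approx}
|t-Mnu|\leq\epsilon|t|\quad\text{for some }u\in Q_\epsilon,\text{ where }M=\lfloor|t|/(n|u|)\rfloor.
\end{equation}
Taking $n=1$, we get $\limsup_te(0,t)/|t|\leq2EL\epsilon$. So $e(0,t)=o(|t|)$ almost surely, and by bounded convergence
\begin{equation}\label{eq:mean}
\int e(0,t)\,d\mu=o(|t|).
\end{equation}
The box $\{-r,\dots,r\}^k$ has an $\epsilon r$--net whose size is bounded independently of $r$. Applying \eqref{eq:mean} to pairs of net points, and using the lipschitz bound, we find that $\frac1r\max_{|s|,|t|\leq r}e(s,t)\to0$ in $L^1$. It tends to $0$ almost surely along some sequence $\bar r_j$.

By this convergence and (H1), $\lambda_U(t-s)$ is a $0$--hyperbolic pseudometric on $[-1,1]^k$, and by homogeneity on $\R^k$. Thus $\lambda_U$ is a seminorm whose associated normed space is a real tree. That space has dimension at most one, so $\lambda_U=|\ell_U|$ for a linear form $\ell_U$. This proves (i) and (ii).

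\textbf{Orthogonality.} Let $U,V\in\mathcal U(\omega)$ be distinct. Choose $u\in\Z^k$ with $\ell_U(u)\neq0$ and $\ell_V(u)\neq0$. Let $M=\lfloor\bar r_j/(3|u|)\rfloor$ and $x_i=\ff((iMu)\omega)$ for $0\leq i\leq3$. By (ii),
\[d_U(x_i,x_{i'})=|i-i'|\,M|\ell_U(u)|+o(M),\]
and likewise for $V$. For large $j$, this contradicts (H3) if $U$ and $V$ are transverse. If $V\propnest U$, then (H4) applied to $x_0,x_1,x_2,x_3$ gives $4M|\ell_U(u)|\leq2M|\ell_U(u)|+o(M)$, again a contradiction. The case $U\propnest V$ is symmetric. This proves (iii).

\textbf{The remaining domains.} Let
\[\Theta(\omega)=\lim_{K\to\infty}\limsup_{|t|\to\infty}\frac1{|t|}\sum_{U\notin\mathcal U(\omega)}[d_U(0,t)]_K.\]
Fix $\epsilon$ and $n$. For long $t$, take $u$ and $M$ as in \eqref{eq:approx}. Join $0$ to $t$ by $M$ steps equal to $nu$, followed by at most $\epsilon|t|$ steps of norm one. For $U\notin\mathcal U(\omega)$ we have $d_U\leq e$. So if $K$ is large in terms of $\epsilon$ and $n$, Lemma \ref{lem:chain} gives
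\[\sum_{U\notin\mathcal U(\omega)}[d_U(0,t)]_K\leq2E^2\Bigl(\sum_{j<M}e(jnu,(j+1)nu)+EL\epsilon|t|\Bigr).\]
By Birkhoff's theorem, $\frac1M\sum_{j<M}e(jnu,(j+1)nu)$ converges almost surely to a function $\phi_{nu}\geq0$ with the same integral as $e(0,nu)$. Since $M\leq|t|/n$,
\[\Theta\leq2E^2\Bigl(\frac1n\sum_{u\in Q_\epsilon}\phi_{nu}+EL\epsilon\Bigr).\]
Integrate, let $n\to\infty$ using \eqref{eq:mean}, and then let $\epsilon\to0$. This shows that $\Theta=0$ almost surely. The sum in (iv) is non-increasing in $K$ and vanishes when $K>EL|t|$, so (iv) follows.
\end{proof}

We restrict to a $\Gamma$--invariant set of full measure on which Theorem \ref{thm:ergodic} holds.

\subsection{Branching domains}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $Z$ trivial. Call $U\in\bS$ \emph{branching} if there is $R\in\mathbb N$ such that $U$ is $(R,\tau)$--branching for every $\tau\in\mathbb N$. Let $\mathcal T(\omega)$ consist of the elements of $\mathcal U(\omega)$ that are not branching. It depends only on the orbit of $\omega$. We claim that for almost every $\omega\in\Omega_{\rm good}$, the forms $\ell_U$ with $U\in\mathcal U(\omega)-\mathcal T(\omega)$ span $(\R^k)^*$.

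Suppose that this fails on a set $\Omega'\subseteq\Omega_{\rm good}$ of positive measure. After shrinking $\Omega'$, there is $R$ such that, for $\omega\in\Omega'$, each $U\in\mathcal T(\omega)$ is $R$--visible from $\ff(\omega)$. After shrinking again, there is $\tau$ such that none of these $U$ is $(R,\tau)$--branching. By Egorov's theorem, we can also assume that $\theta_\omega\leq\eta$ on $\Omega'$ for a single decay function $\eta$. Let $\delta$ and $S_r(x)$ be given by Lemma \ref{lem:count}.

Take $\omega\in\Omega'$ satisfying Proposition \ref{prop:escape}, and a unit vector $v$ annihilated by all $\ell_U$ with $U\notin\mathcal T(\omega)$. Let $(t_m)$ be the resulting sequence. Since $t_m\omega\in\Omega'$, each $U\in\mathcal T(\omega)$ is $R$--visible from $\ff(t_m\omega)$. For the finitely many $U\in\mathcal U(\omega)-\mathcal T(\omega)$, Theorem \ref{thm:ergodic}(i) gives $d_U(0,t_m)=o(|t_m|)$. Hence, for large $m$ and all $K\geq E$,
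\[\sum_{U\notin\mathcal T(\omega)}[d_U(0,t_m)]_K\leq(\eta(K)+\delta)|t_m|.\]
So $\ff(t_m\omega)\in S_{|t_m|}(\ff(\omega))$. This contradiction proves the claim.

Now fix $\omega=(q_N,s_N)_N$ for which the claim holds, and choose branching $U_1,\dots,U_k\in\mathcal U(\omega)$ whose forms $\ell_i$ are a basis. They are pairwise orthogonal. Choose $R$ so that each $U_i$ is $R$--visible from $\ff(\omega)$ and is $(R,\tau)$--branching for all $\tau$. Given $m$, Theorem \ref{thm:ergodic}(ii) provides $r_m\geq m$ such that $e(s,t)\leq r_m/m$ for $|s|,|t|\leq r_m$. No element of $\mathcal U(\omega)$ is properly nested in $U_i$, so \eqref{eq:threshold} gives, for the same $s,t$,
\[\sum_{V\propnest U_i}[d_V(s,t)]_K\leq4\theta_\omega(K/2)\,r_m\quad\text{for }K\geq2E.\]
Thus (1)--(3) hold for the map $t\mapsto\ff(t\omega)$ on $\{-r_m,\dots,r_m\}^k$, with a decay function independent of $m$. These statements involve finitely many points and finitely many bounded integers. By \L o\'s's theorem they hold, for $\mathfrak u$--almost every $N$, for the box $t\mapsto q_N(s_N+t)$ and the $N$th representatives of the $U_i$.
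\end{proof}

\subsection{Subgroups of mapping class groups}
We first identify the subgroup that the proof will produce.

\begin{lem}\label{lem:algebra}
Let $H_\alpha\leq G^\circ$ preserve a multicurve $\alpha$. Let $J$ be a minimal set of pieces such that the kernel $A$ of $\rho_J=\prod_{W\in J}\rho_W$ on $H_\alpha$ is abelian, and let $l$ be the rank of $A$. Then $H_\alpha$ contains $F_2^{|J|}\times\Z^l$.
\end{lem}

\begin{proof}
Such a set $J$ exists by (M1), and $A\cong\Z^l$ is undistorted by (M2). So only finitely many elements of $A$ have stable word length in $G$ below any given bound. Stable length is a conjugacy invariant and $A$ is normal in $H_\alpha$. Hence each element of $A$ has finitely many $H_\alpha$--conjugates, and the centraliser $H'$ of $A$ has finite index in $H_\alpha$.

For $W\in J$, the normal subgroup $N_W=\ker\rho_{J-\{W\}}$ is non-abelian, by minimality. By (M2), $N_W\cap H'$ contains a copy $B_W$ of $F_2$. For $W\neq W'$, we have $[B_W,B_{W'}]\leq N_W\cap N_{W'}=A$, which is central in $H'$. So for $b'\in B_{W'}$, the map $b\mapsto[b,b']$ is a homomorphism $B_W\to A$, and it vanishes on $[B_W,B_W]$. Choose a copy of $F_2$ in each $[B_W,B_W]$. These copies commute with one another and with $A$.
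\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extra}]
If $Z$ has exponential growth, then the theorem for $k+1$ factors and the trivial group gives $F_2^{k+1}\leq H$. So we may assume that $Z$ has subexponential growth, and hence is amenable. After moving $f$ a bounded distance, we may also assume that $H\leq G^\circ$. Apply the preceding constructions to $X=G$. By \eqref{eq:lip},
\[h(\gamma,\omega)=\ff(\omega)^{-1}\ff(\gamma\omega)\]
is an element of $H$ itself, of length at most $L|\gamma|$. It satisfies $h(\gamma'\gamma,\omega)=h(\gamma,\omega)h(\gamma',\gamma\omega)$.

\textbf{An invariant multicurve.} If $U\in\mathcal U(\omega)$, then $\ff(\omega)^{-1}U$ is relevant for $1,h(t,\omega)$ for some $t$. Only finitely many elements of $\mathfrak S$ are relevant for this pair, so $\ff(\omega)^{-1}U$ belongs to $\mathfrak S\subseteq\bS$. By Theorem \ref{thm:ergodic}(iii), $\ff(\omega)^{-1}\mathcal U(\omega)$ is therefore a finite set of disjoint connected subsurfaces of $\Sigma$. There are countably many such sets, so it equals a fixed set $\mathcal U_0$ on some $\Omega'\subseteq\Omega_{\rm good}$ of positive measure.

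Let $\alpha$ be the multicurve formed by the essential boundary curves of the elements of $\mathcal U_0$, including the cores of the annuli. No element of $\mathcal U_0$ is properly nested in a piece of $\alpha$. Let $H_\alpha$ be the stabiliser of $\alpha$ in $H$. If $\omega,\gamma\omega\in\Omega'$, then $\ff(\omega)\mathcal U_0=\mathcal U(\omega)=\mathcal U(\gamma\omega)=\ff(\gamma\omega)\mathcal U_0$. Thus
\begin{equation}\label{eq:return}
h(\gamma,\omega)\in H_\alpha\quad\text{whenever }\omega,\gamma\omega\in\Omega'.
\end{equation}
Take $J$, $A$ and $l$ from Lemma \ref{lem:algebra}. Since $A\cong\Z^l$ is undistorted,
\begin{equation}\label{eq:fibres}
\text{each fibre of }\rho_J\text{ has }O(r^l)\text{ elements of length at most }Lr,
\end{equation}
uniformly over the fibres. For $W\in J$ and $\omega\in\Omega'$, write $\ell^\omega_W$ for the form associated to the domain $\ff(\omega)W$.

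\begin{claim}\label{claim:span}
For almost every $\omega\in\Omega'$, the forms $\ell_W^\omega$ with $W\in J$ span $(\R^k)^*$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:span}]
For $\epsilon>0$, let
\[S_r=\{h\in H_\alpha:|h|\leq Lr\text{ and }\sigma_W(1,h)\leq\epsilon r\text{ for all }W\in J\}.\]
By (M5), $|\rho_J(S_r)|\leq e^{C\epsilon r+C}$, with $C$ independent of $\epsilon$ and $r$. By \eqref{eq:fibres}, we can fix $\epsilon$ so that $|S_r|\leq e^{cr/4}$ for large $r$. Put $S_r(x)=xS_r$, and let $\omega\in\Omega'$ satisfy Proposition \ref{prop:escape}.

Suppose that some unit vector $v$ is annihilated by every $\ell_W^\omega$. Let $(t_m)$ be the resulting sequence, and put $h_m=h(t_m,\omega)$. Then $h_m\in H_\alpha$ by \eqref{eq:return}, and $h_m\notin S_{|t_m|}$. For $W\in J$, the only element of $\mathcal U_0$ that can be nested in $W$ is $W$ itself. So Theorem \ref{thm:ergodic} gives
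\[\sigma_W^K(1,h_m)\leq\theta_\omega(K)|t_m|+d_W(1,h_m),\qquad d_W(1,h_m)=o(|t_m|).\]
By Lemma \ref{lem:decay}, $\sigma_W(1,h_m)\leq\epsilon|t_m|$ for large $m$. Then $h_m\in S_{|t_m|}$, a contradiction.
\end{proof}

In particular, $|J|\geq k$. If $|J|>k$, then $H$ contains $F_2^{k+1}$ by Lemma \ref{lem:algebra}. So assume that $|J|=k$. Then $H$ contains $F_2^k\times\Z^l$, and it remains to bound the growth of $Z$.

\begin{claim}\label{claim:linear}
There are a set $\Omega''\subseteq\Omega'$ of positive measure and a constant $C$ such that, for all $\omega\in\Omega''$, $W\in J$ and $r\geq1$,
\[\bigl|\{\rho_W(h(\gamma,\omega)):|\gamma|\leq r,\ \gamma\omega\in\Omega''\}\bigr|\leq Cr.\]
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:linear}]
Since $|J|=k$, Claim \ref{claim:span} shows that almost surely every $\ell_W^\omega$ is non-zero. After shrinking $\Omega'$, there is a single $u\in\Z^k$ with $\ell_W^\omega(u)\neq0$ for all $W\in J$ and $\omega\in\Omega'$. We may treat the $W\in J$ one at a time, shrinking the set each time.

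Fix $W$ and $\omega\in\Omega'$, and put $a=|\ell_W^\omega(u)|>0$. For $n\in\Z$, pick a vertex $p_n\in\pi_W(h(nu,\omega))$. Consecutive $p_n$ are boundedly far apart, and $d(p_0,p_n)=a|n|+o(|n|)$. Hence $(p_n\mid p_{n+1})_{p_0}\geq a|n|-o(|n|)$. For small $\nu>0$, the chain inequality for visual metrics gives
\[e^{-\nu(p_n\mid p_{n'})_{p_0}}\leq2\sum_{n\leq j<n'}e^{-\nu(p_j\mid p_{j+1})_{p_0}}\quad\text{for }n<n'.\]
So $p_{\pm n}$ converges, as $n\to+\infty$, to a point $\zeta^\pm(\omega)\in\partial\mathcal CW$, and $(p_{\pm n}\mid\zeta^\pm(\omega))_{p_0}\geq an-o(n)$. By Theorem \ref{thm:ergodic}(ii), $(p_{-n}\mid p_n)_{p_0}=o(n)$ along a subsequence. Therefore $\zeta^+(\omega)\neq\zeta^-(\omega)$.

Let $\Lambda(\omega)$ be the set of vertices $x$ of $\mathcal CW$ with $(\zeta^-(\omega)\mid\zeta^+(\omega))_x\leq D_0$, where $D_0$ is large in terms of the hyperbolicity constant. It is at uniformly bounded Hausdorff distance from a line joining the two boundary points that is geodesic up to a uniform additive error. So $\Lambda(\omega)$ is unbounded, and there is a map $\beta_\omega:\Lambda(\omega)\to\Z$ that preserves distances up to an additive constant $D$ independent of $\omega$.

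Suppose that also $\gamma\omega\in\Omega'$, and put $g=\rho_W(h(\gamma,\omega))$. The element $h(\gamma,\omega)h(nu,\gamma\omega)$ is within $L|\gamma|$ of $h(nu,\omega)$, by \eqref{eq:lip}. So $g\zeta^\pm(\gamma\omega)=\zeta^\pm(\omega)$, and $g\Lambda(\gamma\omega)=\Lambda(\omega)$.

By acylindricity, there is $D_1$ such that, whenever $d(x,y)\geq D_1$, at most $D_1$ elements of $\MCG(W)$ move both $x$ and $y$ by at most $D$. Since $\mathcal CW$ is countable, we can fix such a pair $x,y$ and a set $\Omega''\subseteq\Omega'$ of positive measure on which $x,y\in\Lambda(\omega)$.

Now let $\omega,\gamma\omega\in\Omega''$ with $|\gamma|\leq r$, and let $g$ be as above. Then $gx,gy\in\Lambda(\omega)$. We have $d(x,gx)=O(r)$, because projections are lipschitz, and $d(gx,gy)=d(x,y)$. So the pair $(\beta_\omega(gx),\beta_\omega(gy))$ takes $O(r)$ values, uniformly in $\omega$. If $g$ and $g'$ give the same pair, then $g^{-1}g'$ moves $x$ and $y$ by at most $D$. Each pair therefore arises from at most $D_1$ elements.
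\end{proof}

\textbf{Conclusion.} Let $n_r(\omega)$ be the number of $\gamma\in\Gamma$ with $|\gamma|\leq r$ and $\gamma\omega\in\Omega''$. The map $\gamma\mapsto h(\gamma,\omega)$ is at most $\kappa$--to--one. By Claim \ref{claim:linear} and \eqref{eq:fibres}, there is $C'$ with $n_r(\omega)\leq C'r^{k+l}$ for all $\omega\in\Omega''$.

For general $\omega$, either $n_r(\omega)=0$, or $\gamma_0\omega\in\Omega''$ for some $|\gamma_0|\leq r$. In the second case $n_r(\omega)\leq n_{2r}(\gamma_0\omega)$. So $n_r\leq C'(2r)^{k+l}$ almost everywhere. Since $\Gamma$ preserves $\mu$,
\[\mu(\Omega'')\,(2r+1)^k\,|B_Z(r)|=\int n_r\,d\mu\leq C'(2r)^{k+l}\]
for every integer $r\geq1$. Hence $|B_Z(r)|=O(r^l)$.
\end{proof}

\end{document}
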